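# Quasi-periodic solutions of fully nonlinear wave equations and of the compressible Euler equations in one dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a KAM theorem for autonomous reversible wave equations in one space dimension whose nonlinearity depends on all derivatives of order at most two. It gives smooth quasi-periodic solutions, with any number of frequencies, for quasi-linear and fully nonlinear Klein–Gordon equations with almost every mass. It also gives smooth quasi-periodic sound waves for the compressible Euler equations, for almost every entropy profile.

## 1. Introduction

### 1.1 Known results

Quasi-periodic solutions of semilinear wave equations go back to Kuksin [K], Wayne [W] and Pöschel [P]. Berti, Biasco and Procesi [BBP] allowed first derivatives in the nonlinearity. With second derivatives the characteristics depend on the solution, and arbitrarily small solutions can form shocks [L, KM]. The best results in this case are the following.

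* Rabinowitz [Ra] found periodic solutions of forced fully nonlinear equations with dissipation.
* Quasi-periodic solutions are known for Kirchhoff equations [M, CM, CGZ], where the wave speed does not depend on $x$.
* Berti, Feola, Procesi and Terracina [BFPT] proved reducibility of *linear* Klein–Gordon equations with quasi-periodic perturbations of order two. They pointed out that no KAM theorem was known for nonlinearities with two space derivatives. Chatzikaleas and Smulevici [CS] simplified the linear reduction by using null coordinates.
* Among related models with asymptotically linear dispersion, KAM theorems are known for the Degasperis–Procesi equation [FGP] and for traveling waves of the Euler–Poisson system with cubic pressure [FR]. The principal part of the latter is a pair of uncoupled Burgers operators.
* For the non-isentropic Euler equations, Temple and Young [TY] obtain time-*periodic* "pure tones" for generic entropy profiles. They note the lack of a nonlinear superposition principle and raise the question of almost periodic solutions.

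I know of no earlier KAM theorem for general quasi-linear wave equations, and of no earlier construction of smooth sound waves with two or more independent frequencies for the one-dimensional Euler equations. This paper provides both.

### 1.2 Results

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, and let $\theta$ range in an open subset of a Euclidean space. Consider
$$u_{tt}-u_{xx}+V(\theta,x)u=f(\theta,x,u,u_t,u_x,u_{tt},u_{tx},u_{xx}),\qquad x\in\mathbb T .\tag{1}$$
We seek solutions odd in $x$. They satisfy Dirichlet conditions on $[0,\pi]$. We assume:

**(H1)** $V$ is real, smooth and even in $x$, and $H_\theta=-\partial_x^2+V$ is strictly positive on odd functions.

**(H2)** $f$ is real and smooth for small values of its last six arguments, and vanishes to second order in them. It is parity preserving and reversible:
$$f(\theta,-x,-u,-u_t,u_x,-u_{tt},u_{tx},-u_{xx})=-f,\qquad f(\theta,x,u,-u_t,u_x,u_{tt},-u_{tx},u_{xx})=f .$$

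Let $\lambda_1^2<\lambda_2^2<\cdots$, with $\lambda_j>0$, be the eigenvalues of $H_\theta$ on odd functions. Let $e_j$ be real eigenfunctions with $\int_{\mathbb T}e_j^2=\pi$. Put $\lambda_0=0$ and $\lambda_{-j}=-\lambda_j$. Fix a set $\mathbb S$ of $d\ge1$ positive integers, use it to index $\mathbb R^d$ and $\mathbb T^d$, and put
$$\bar\omega=(\lambda_j)_{j\in\mathbb S},\qquad \mathcal J=\mathbb Z\setminus(\mathbb S\cup-\mathbb S).$$

Call $\theta$ *admissible* if:

**(A1)** the partial derivatives of $\bar\omega$ of orders $\ge1$ at $\theta$ span $\mathbb R^d$;

**(A2)** $\bar\omega\cdot\ell+\lambda_j-\lambda_{j'}\ne0$ for all $\ell\in\mathbb Z^d\setminus\{0\}$ and $j,j'\in\mathcal J$.

Call $a\in\mathbb R^d$ *realized* if (1) has a solution $u(\omega t,x)$, with $\omega$ Diophantine and $u\in C^\infty(\mathbb T^{d+1})$ odd in $x$, such that
$$u=\sum_{j\in\mathbb S}a_j\cos\varphi_j\,e_j(x)+\tilde u,\qquad \|\tilde u\|_{C^2}\le|a|^{3/2},\qquad|\omega-\bar\omega|\le|a|^{1/2},$$
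where $\tilde u$ is orthogonal to every $\cos\varphi_j\,e_j$.

**Theorem 1.** *Assume (H1) and (H2). For almost every admissible $\theta$, all $a$ in a set of Lebesgue density one at the origin are realized. The corresponding solutions are linearly stable, in the sense that every finite-energy odd solution of the linearized equation is $O(1+|t|)$ in $H^1\times L^2$.*

No twist condition is imposed on $f$, and quadratic terms are allowed.

**Corollary 2.** *Let $V=m$ and let $f$ satisfy (H2). For almost every $m>0$, the conclusion of Theorem 1 holds for every $\mathbb S$.*

An example is $u_{tt}-(K(u_x))_x+mu=0$, for any smooth $K$ with $K'(0)=1$.

In the mass coordinate $y\in\mathbb T$, smooth flows of an ideal gas with exponent $\Gamma>1$ satisfy
$$\mathsf v_t=\mathsf u_y,\qquad \mathsf u_t+\mathsf p_y=0,\qquad \mathsf s_t=0,\qquad \mathsf p=e^{\mathsf s}\mathsf v^{-\Gamma}.\tag{2}$$
Each smooth even entropy profile $\mathsf s(y)$ gives a rest state $\mathsf u=0$, $\mathsf p=1$, $\bar{\mathsf v}=e^{\mathsf s/\Gamma}$. Its acoustic modes are the odd solutions of $-(\mathsf c^2\phi_j')'=\Omega_j^2\phi_j$, where $\mathsf c^2=\Gamma/\bar{\mathsf v}$.

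Say that $\mathsf s$ *carries* $\mathbb S$ if, for all $a$ in a set of density one at the origin, (2) has a $C^\infty$ quasi-periodic solution
$$\mathsf u=\mathsf w_t,\qquad\mathsf v=\bar{\mathsf v}+\mathsf w_y,\qquad \mathsf w=\sum_{j\in\mathbb S}a_j\cos(\omega_jt)\,\phi_j(y)+o(|a|)\ \text{ in }C^2,$$
with $\omega$ Diophantine, $\omega_j=\Omega_j+o(1)$, and $\mathsf w$ odd in $y$. Such a solution also describes a gas between rigid walls at $y=0$ and $y=\pi$.

**Theorem 3.** *(a) Let $E$ be a finite-dimensional space of smooth even functions containing $\cos 2jy$ for all $j\in\mathbb S$. Then almost every $\mathsf s\in E$ carries $\mathbb S$.*

*(b) Let $\mathsf s=\mathsf s_*+\sum_{n\ge0}\epsilon_ng_n\cos ny$, where $\mathsf s_*$ is smooth and even, $\epsilon_n>0$ decreases faster than any power, and the $g_n$ are independent standard Gaussians. Then almost surely $\mathsf s$ carries every finite $\mathbb S$.*

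For $d=1$, the statement in [TY] allows rougher profiles and a full interval of amplitudes. We do not use that result or recover it.

### 1.3 Method

We follow the idea of Feola and Procesi [FP], which builds on [BBM]. The linearized operator is regularized by a diffeomorphism of space, a reparametrization of time and a multiplication operator. It is then diagonalized by a KAM scheme and inverted within a Nash–Moser iteration. For a wave operator, the first two changes merge into the null coordinates of [CS].

Three further devices handle the autonomous nonlinear problem.

1. Parity turns the second order equation into one transport equation with a remainder of order $-1$.
2. The excited modes stay in one $2d\times2d$ block, which is never diagonalized. Action-angle variables are not needed.
3. The KAM scheme uses no regularity in $x$. That regularity is recovered from an elliptic equation.

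Fixing the amplitudes and solving for the frequencies comes from [CW]. Cutting off small divisors, so that every object is defined for all parameters, is used for instance in [BBHM]. The measure estimates use ideas of [Ru, BaBM, P].

## 2. Tools

### 2.1 Norms

Fix an integer $k$ and a compact box $\mathcal P$ of parameters. A *family* is a Banach-space-valued function $u(p,y)$ on $\mathcal P\times\mathbb T^n$ that is $C^k$ in $p$ with values in $C^\infty_y$. For integers $s\ge k$ put
$$\|u\|_s=\max\{\sup|D_p^iD_y^ju|:\ i\le k,\ i+j\le s\}.$$
For functions of $p$ alone this is the $C^k$ norm. Constants in $\lesssim$ may depend on the fixed data and on regularity indices. Smallness thresholds never depend on the running index $s$.

Let $N_n=2^{(3/2)^n}$. Let $S_n$ be a smooth radial Fourier cutoff in $y$, equal to $1$ up to frequency $N_n$ and to $0$ beyond $2N_n$. We use the following standard facts, for $s\ge s_0\ge k+1$ and $b\ge0$. They follow from the usual $C^s$ estimates by differentiating in $p$.

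**(T1)** $\|S_nu\|_{s+b}\lesssim N_n^b\|u\|_s$ and $\|(1-S_n)u\|_s\lesssim N_n^{-b}\|u\|_{s+b}$. Also
$$\|u\|_s\|v\|_{s_0+b}\lesssim\|u\|_{s+b}\|v\|_{s_0}+\|u\|_{s_0}\|v\|_{s+b}.$$

**(T2)** $\|uv\|_s\lesssim\|u\|_s\|v\|_{s_0}+\|u\|_{s_0}\|v\|_s$. If $g$ is smooth, $g(p,y,0)=0$ and $\|u\|_{s_0}$ is small, then $\|g(p,y,u)\|_s\lesssim\|u\|_s$. The same holds for $(1+u)^{-1}-1$ in a Banach algebra.

**(T3)** If $\|v\|_{s_0}$ is small, then $\Phi=\mathrm{id}+v$ is a diffeomorphism, $\|\Phi^{-1}-\mathrm{id}\|_s\lesssim\|v\|_s$, and $\|u\circ\Phi^{\pm1}\|_s\lesssim\|u\|_s+\|v\|_s\|u\|_{s_0}$.

**(T4)** A Fourier multiplier whose symbol has polynomially growing $C^k(\mathcal P)$ norm loses a fixed number of derivatives, independent of $s$.

### 2.2 Regularized inverses

Consider the convex set of matrices $L=z\,\mathrm{Id}+Y$ of a fixed size, with $z\in\mathbb R$ and $\|Y\|\le1$. Fix a smooth $\chi$ equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. For $0<\alpha\le1$ put
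$$\Delta(L)=\min(1,|\det L|),\qquad L^{[\alpha]}=\chi(|\det L|/\alpha)\,L^{-1},$$
with $L^{[\alpha]}=0$ for singular $L$. Thus $L^{[\alpha]}=L^{-1}$ when $\Delta(L)\ge\alpha$.

If $|z|>2$, then $\Delta(L)=1$ and $\|L^{-1}\|<1$. The matrices with $|z|\le2$ form a compact set. Hence $\Delta$ is Lipschitz, and by Cramer's rule the $i$-th derivative of $L\mapsto L^{[\alpha]}$ is $O(\alpha^{-i-1})$.

Fix $0<\gamma\le1/8$ and $\tau>0$, to be chosen in Section 6. Write
$$\langle\ell\rangle=\max(1,|\ell|),\qquad\gamma_\ell=\gamma\langle\ell\rangle^{-\tau},\qquad\partial_\omega=\omega\cdot\partial_\varphi .$$

### 2.3 One convergence lemma

**Lemma 4.** *Let $W_n(s)\ge0$ be nondecreasing in $s\ge s_0$. Suppose that for $n<n_*$, $s\ge s_0$ and $b\ge0$,*
$$W_{n+1}(s)\le C_{s,b}N_n^\sigma\big(N_n^{-b}W_n(s+b)+W_n(s_0)W_n(s)\big).\tag{3}$$
*Put $b_0=6\sigma+4$. If $W_0(s_0+b_0)$ is small enough, then*
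$$W_n(s)\lesssim N_n^{-2\sigma-2}\,W_0(s+b_0)\qquad(n\le n_*,\ s\ge s_0).$$
*The threshold and the constants do not depend on $n_*$.*

*Proof.* Suppose $W_i(s_0)\le1$ for $i\le n$. Use (3) with $b=0$, together with $\prod_{i<n}N_i\le N_n^2$ and $C^n\lesssim N_n$. This gives $W_n(s)\lesssim N_n^{2\sigma+1}W_0(s)$.

Put $x_n(s)=N_n^{2\sigma+2}W_n(s)$. Then (3) with $b=b_0$ gives
$$x_{n+1}(s)\le C_sW_0(s+b_0)+C_sN_n^{-1}x_n(s_0)x_n(s).$$
For $s=s_0$, induction yields $x_n(s_0)\le CW_0(s_0+b_0)\le1$, which also justifies the supposition. For general $s$ the bound follows because $C_sN_n^{-1}\le\frac12$ for large $n$. ∎

We apply this lemma to three iterations. In each, step $n$ is defined and satisfies (3) as long as $\sum_{i\le n}N_i^\sigma W_i(s_0)$ is small. The lemma guarantees this inductively, so the iterations never stop. We always take $\sigma\ge\tau+1$.

### 2.4 Straightening a vector field

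The next lemma is a version of the Arnold–Moser theorem; compare [FGMP].

**Lemma 5.** *Let $\omega(p)$ be bounded in $C^k$. There are $\sigma_1,\delta>0$ with the following property. Let $g$ be a real family on $\mathbb T^{d+1}$, even under $(\varphi,x)\mapsto(-\varphi,-x)$, with $\|g\|_{\sigma_1}\le\delta$. Then there are a real $c(p)$ and a real family $\beta$, odd under this reflection, with*
$$\|c-1\|_k\lesssim\|g\|_{\sigma_1},\qquad\|\beta\|_s\lesssim\|g\|_{s+\sigma_1}.$$
*At each $p$ where $|\omega\cdot\ell+cj|\ge2\gamma_\ell$ for all $(\ell,j)\ne0$, they satisfy*
$$\big(\partial_\omega+(1+g)\partial_x\big)(x+\beta)=c .$$

*Proof.* Start from $c_0=1$ and $g_0=g$. Define
$$\hat\beta_n(\ell,j)=\mathrm i\,(\omega\cdot\ell+c_nj)^{[\gamma_\ell]}\,\widehat{S_ng_n}(\ell,j),\qquad\Phi_n=(\varphi,x+\beta_n),$$
$$c_{n+1}=c_n+\hat g_n(0,0),\qquad g_{n+1}=\big((1-S_n)g_n+g_n\partial_x\beta_n\big)\circ\Phi_n^{-1}.$$
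Reality and parity are preserved. By (T4), $\|\beta_n\|_{s+1}\lesssim N_n^\sigma\|g_n\|_s$ for some $\sigma$. By (T1)–(T3), $W_n(s)=\|g_n\|_s$ satisfies (3) with $s_0=k+1$. So Lemma 4 applies, and $c_n\to c$.

Write $\Phi_{n-1}\circ\dots\circ\Phi_0=(\varphi,x+B_n)$. Then
$$\|B_{n+1}-B_n\|_s\lesssim\|\beta_n\|_s+\|B_n\|_s\|\beta_n\|_{s_0}.$$
By the discrete Gronwall inequality, $B_n$ converges to a family $\beta$ with the stated bound.

We have $|c-c_n|\lesssim\delta N_n^{-2\sigma-2}$. At a parameter as in the statement, it follows that $|\omega\cdot\ell+c_nj|\ge\gamma_\ell$ for $0<|(\ell,j)|\le2N_n$. Therefore $(\partial_\omega+c_n\partial_x)\beta_n=\hat g_n(0,0)-S_ng_n$. Thus $\Phi_n$ carries $\partial_\omega+(c_n+g_n)\partial_x$ to $\partial_\omega+(c_{n+1}+g_{n+1})\partial_x$. Let $n\to\infty$. ∎

## 3. Spectral setting and block diagonalization

Condition (A1) is open. It therefore suffices to prove Theorem 1 on a closed cube $Q$ on which (A1) holds with derivatives of order at most some $r$. Put
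$$k=4d^2r+1,\qquad\mathcal P=Q\times[0,1].$$
The last coordinate of $\mathcal P$ is used only in Step 6 of Section 4.

Let $L^2_0$ and $H_0^{\pm1}$ denote spaces of complex functions on $\mathbb T$ with zero mean, and let $P$ remove the mean. Superscripts $e$ and $o$ denote even and odd parts in $x$. For $z$ of zero mean put $\mathcal Kz=\partial_x^{-1}z^e$, which is odd. For $j\ge1$ let
$$z_{\pm j}=e_j'/\lambda_j\pm\mathrm ie_j .$$
A direct computation gives
$$(-\partial_x+V\mathcal K)z_j=-\mathrm i\lambda_jz_j\qquad(j\ne0).\tag{4}$$
Let $\mathbf 1_j$ be the standard basis of $\ell^2=\ell^2(\mathbb Z\setminus\{0\})$.

**Lemma 6.** *With a suitable choice of signs of the $e_j$, we have $\lambda_j=j+O(1/|j|)$ in $C^k(Q)$ and $z_j=e^{\mathrm ijx}+O(1/|j|)$ in $C^k(Q;L^2)$. The map $U:\mathbf 1_j\mapsto z_j$ is an isomorphism $\ell^2\to L^2_0$ of class $C^k$ in $\theta$. It maps the domain of $\mathrm{diag}(\lambda_j)$ onto $H^1_0$.*

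*Proof.* Let $j$ be large. On the circle $|\zeta-j^2|=j/2$ the resolvents of $H_\theta$ and $-\partial_x^2$ are $O(1/j)$. Their difference and its $\theta$-derivatives are thus $O(j^{-2})$. Integrating over the circle gives $e_j-\sin jx=O(1/j)$ in $C^k(Q;L^2)$.

The identity $(\lambda_j^2-j^2)(e_j,\sin jx)=(Ve_j,\sin jx)$ gives the estimate for $\lambda_j$. The eigenvalue equation then gives $(e_j-\sin jx)''=O(j)$, and interpolation gives $(e_j-\sin jx)'=O(1)$. This proves the estimate for $z_j$. So $U$ differs from Fourier synthesis by a $C^k$ family of Hilbert–Schmidt operators.

Finally,
$$Uy=\partial_x\sum_{j\ge1}(y_j+y_{-j})e_j/\lambda_j+\mathrm i\sum_{j\ge1}(y_j-y_{-j})e_j .$$
The two terms are the even and odd parts of $Uy$. The remaining claims follow from the spectral theorem for $H_\theta$. ∎

Split $\ell^2=\bigoplus_{j\in\mathcal J}E_j$, where $E_0=\mathrm{span}\{\mathbf 1_{\pm j}:j\in\mathbb S\}$ and $E_j=\mathbb C\mathbf 1_j$ for $j\ne0$. Let $\Lambda$ equal $\lambda_j$ on $E_j$; in particular $\Lambda=0$ on $E_0$. Let $\mathfrak A$ be the space of matrices with
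$$|R|^2=\sum_{j\ne0}|j|^{1/2}\|R\mathbf 1_j\|_{\ell^2}^2<\infty .$$
It is a Banach algebra, since $|RR'|\le\|R\|_{\rm op}|R'|\le|R||R'|$.

Let $\nu\in\mathbb R^d$, let $Z\in\mathfrak A$ be small and block diagonal, and let $D_j$ be the blocks of $D=\Lambda+Z$. The *divisors of $(\nu,Z)$ at* $\ell\in\mathbb Z^d$ are:

* **(D1)** the numbers $\nu\cdot\ell+n$, for $n\in\mathbb Z$ and $(\ell,n)\ne0$;
* **(D2)** the maps $\nu\cdot\ell-D_j$ on $E_j$, for $(\ell,j)\ne0$;
* **(D3)** the maps $X\mapsto(\nu\cdot\ell)X-D_jX+XD_{j'}$ on $\mathrm{Hom}(E_{j'},E_j)$, for $(\ell,j-j')\ne0$.

All have the form considered in §2.2, with size at most $4d^2$. Call $(\nu,Z)$ *nonresonant* if $\Delta(L)\ge4\gamma_\ell$ for every $\ell$ and every divisor $L$ at $\ell$.

**Lemma 7.** *Let $\nu(p)$ be bounded in $C^k$. There are $\sigma_2,\delta>0$ with the following property. For each $\mathfrak A$-valued family $R$ on $\mathbb T^d$ with $\|R\|_{\sigma_2}\le\delta$, there are a block diagonal $Z(p)$ and a family $\Psi$ with*
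$$\|Z\|_k\lesssim\|R\|_{\sigma_2},\qquad\|\Psi^{\pm1}-1\|_s\lesssim\|R\|_{s+\sigma_2}.$$
*Wherever $(\nu,Z)$ is nonresonant, $\Psi^{\pm1}$ preserve the domain of $\Lambda$, and*
$$\big(\partial_\nu-\mathrm i(\Lambda+R)\big)\Psi=\Psi\big(\partial_\nu-\mathrm i(\Lambda+Z)\big).\tag{5}$$

*Proof.* Let $[R]$ be the block diagonal part of the $\varphi$-average of $R$. Start from $Z^{(0)}=0$ and $R_0=R$. Define $X_n$ by $[X_n]=0$ and
$$\hat X_n(\ell)_{jj'}=L^{[\gamma_\ell]}\,\widehat{S_nR_n}(\ell)_{jj'},$$
where $L$ is the corresponding divisor (D3) of $(\nu,Z^{(n)})$. Put
$$Z^{(n+1)}=Z^{(n)}+[R_n],\qquad R_{n+1}=(1+X_n)^{-1}\big((1-S_n)R_n+R_nX_n-X_n[R_n]\big).$$

By Lemma 6, the $p$-derivatives of $L$ are $O(\langle\ell\rangle)$, uniformly in $j,j'$. The space $\mathfrak A$ is a weighted Hilbert sum of its blocks, so §2.2 and (T4) give $\|X_n\|_s\lesssim N_n^\sigma\|R_n\|_s$. By (T1) and (T2), $W_n(s)=\|R_n\|_s$ satisfies (3). By Lemma 4 and the discrete Gronwall inequality, $Z^{(n)}$ and $\Psi_n=(1+X_0)\cdots(1+X_{n-1})$ converge, with the stated bounds.

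Suppose $(\nu,Z)$ is nonresonant. Since $|Z-Z^{(n)}|\lesssim\delta N_n^{-2\sigma-2}$, the divisors at step $n$ have $\Delta\ge\gamma_\ell$ for $|\ell|\le2N_n$. Hence, with $\mathcal N_n=\partial_\nu-\mathrm i(\Lambda+Z^{(n)})$,
$$\mathcal N_nX_n-X_n\mathcal N_n=\mathrm i(S_nR_n-[R_n]).\tag{6}$$
In particular $X_n$ has bounded commutator with $\Lambda$, and
$$(\mathcal N_n-\mathrm iR_n)(1+X_n)=(1+X_n)(\mathcal N_{n+1}-\mathrm iR_{n+1}).$$
Compose these identities and pass to the limit in each matrix entry. This gives (5) entrywise. It follows that $\Lambda\Psi-\Psi\Lambda$ is bounded and small. Hence $\Psi$ is close to the identity also on the domain of $\Lambda$, and (5) holds there. ∎

## 4. Inverting the linearized operator

Fix $\kappa>0$. We consider amplitudes $a=\varepsilon\xi$ in the cone given by $|\xi|=1$ and $\min_j|\xi_j|\ge\kappa$. All estimates are uniform in $\xi$ and in small $\varepsilon>0$.

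Let $\mathcal X$ be the space of smooth real functions on $\mathbb T^{d+1}$ that are even in $\varphi$ and odd in $x$. Let $\Pi$ be the orthogonal projection onto
$$\mathcal Y=\mathrm{span}_{\mathbb C}\{e^{\pm\mathrm i\varphi_j}e_j:\ j\in\mathbb S\}.$$
For $w=(v,\eta)\in\mathcal X\times\mathbb R^d$ put
$$\omega=\bar\omega+\eta,\qquad u=\sum_{j\in\mathbb S}\xi_j\cos\varphi_j\,e_j+(1-\Pi)v,$$
$$F(w)=(\partial_\omega^2-\partial_x^2+V)u-\varepsilon^{-1}f(\theta,x,\varepsilon u,\varepsilon\partial_\omega u,\dots,\varepsilon u_{xx})\in\mathcal X .$$
If $F(w)=0$, then $\varepsilon u(\omega t,x)$ solves (1). By (H2), $\|F(0)\|_s\lesssim\varepsilon$.

**Proposition 8.** *There are $\sigma\ge k+3$ and $\delta>0$ with the following property. To each family $w$ with $\varepsilon+\|w\|_\sigma\le\delta$ one can associate $\nu(w)$, $Z(w)$ and a linear operator $T(w):\mathcal X\to\mathcal X\times\mathbb R^d$, defined for all $p$, such that:*

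1. $\|\nu-\bar\omega\|_k+\|Z\|_k\lesssim\varepsilon+\|w\|_\sigma$.
2. $\|T(w)g\|_s\lesssim\|g\|_{s+\sigma}+\|w\|_{s+\sigma}\|g\|_\sigma$ *for all* $s\ge k+1$.
3. $F'(w)T(w)=\mathrm{Id}$ *at each $p$ where $(\nu,Z)$ is nonresonant.*
4. *If $w,w'$ depend only on $\theta$, then* $|\nu(w)-\nu(w')|+|Z(w)-Z(w')|\lesssim\|w-w'\|_\sigma$.

*Proof.* Call a family *small* if its $s$-norm is $\lesssim\varepsilon+\|w\|_{s+\sigma}$ for all $s$. Call an operator *tame* if it satisfies the bound in item 2. We increase $\sigma$ and decrease $\delta$ finitely many times. With this convention, compositions of tame operators are tame. Call $p$ *good* if the pair $(\nu,Z)$ constructed below is nonresonant at $p$.

We have $F'(w)(h,\hat\eta)=\mathcal L(1-\Pi)h+\partial_\eta F\cdot\hat\eta$, where
$$\mathcal L=\partial_\omega^2-\partial_x^2+V+\sum_{i+j\le2}a_{ij}\,\partial_\omega^i\partial_x^j$$
and the $a_{ij}$ are real and small. Let $I$ and $J$ be the reflections $\varphi\mapsto-\varphi$ and $x\mapsto-x$. By (H2), $Ia_{ij}=(-1)^ia_{ij}$ and $Ja_{ij}=(-1)^ja_{ij}$. So $\mathcal L$ commutes with $I$ and $J$.

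**Step 1. Null coordinates.** Factoring the principal part gives
$$\mathcal L=\tfrac12b_2(X_+X_-+X_-X_+)+b_+X_++b_-X_-+b_0,\qquad X_\pm=\partial_\omega+c_\pm\partial_x .$$
Here $c_\pm\mp1$, $b_2-1$, $b_\pm$ and $b_0-V$ are small. The functions $b_0,b_2$ are invariant under $I$ and $J$, and
$$Ic_+=Jc_+=-c_-,\qquad Jb_+=-Ib_+=b_- .$$
In particular $JX_+J=X_-$ and $IX_+I=-X_-$.

Apply Lemma 5 to $g=c_+-1$, and put
$$\nu=\omega/c,\qquad\partial_\pm=\partial_\nu\pm\partial_x,\qquad\Phi(\varphi,x)=(\varphi-\nu\beta^e,\ x+\beta^o).$$
Since $IJ\beta=-\beta$, the function $\beta^e$ is odd in $\varphi$ and $\beta^o$ is even in $\varphi$. So the diffeomorphism $\Phi$ commutes with $I$ and $J$.

At good $p$, the divisors (D1) and Lemma 5 give $X_+(x+\beta)=c$. Hence
$$X_+(\varphi-\nu\beta^e)=\nu\,(c-X_+\beta^e),\qquad X_+(x+\beta^o)=c-X_+\beta^e .$$
Thus $\Phi$ carries $X_+$ to $Y_+$, and by reflection it carries $X_-$ to $Y_-$, where
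$$Y_\pm=\big((c-X_\pm\beta^e)\circ\Phi^{-1}\big)\,\partial_\pm .$$

For every $p$, define $\tilde{\mathcal L}$ from the formula for $\mathcal L$ by replacing $X_\pm$ with $Y_\pm$ and each coefficient $b$ with $b\circ\Phi^{-1}$. At good $p$,
$$\mathcal L(h\circ\Phi)=(\tilde{\mathcal L}h)\circ\Phi .$$
For every $p$ we have $JY_+J=Y_-$ and $IY_+I=-Y_-$. Consequently
$$\tilde{\mathcal L}=\rho\,(\partial_\nu^2-\partial_x^2+2A_0\partial_\nu+2B\partial_x+V+q_0),$$
with $\rho-1$, $A_0$, $B$, $q_0$ small. The function $A_0$ is odd in $\varphi$ and even in $x$, $B$ is even in $\varphi$ and odd in $x$, and $\rho,q_0$ are even in both.

**Step 2. A transport equation.** Let $\psi=\partial_x^{-1}B$, which is even in both variables. Then
$$\mathcal L_1:=e^{-\psi}\rho^{-1}\tilde{\mathcal L}e^\psi=\partial_\nu^2-\partial_x^2+2A\partial_\nu+V+q_1=(\partial_-+A)(\partial_++A)+V+q_2 .$$
Here $A=A_0+\partial_\nu\psi$, $q_1$ and $q_2=q_1-\partial_-A-A^2$ are small. The functions $A$ and $q_1$ have the parities of $A_0$ and $q_0$.

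On functions with zero mean in $x$ define
$$\mathcal M=\partial_-+PA+P(V+q_2)\mathcal K .$$
If $h$ is odd in $x$, then $(\partial_++A)h$ has zero mean and even part $h_x$. Therefore $\mathcal M(\partial_++A)h=\mathcal L_1h$. Conversely,
$$\mathcal Mz=g\ \text{ with $g$ odd in }x\quad\Longrightarrow\quad\mathcal L_1\mathcal Kz=g.\tag{7}$$
To see this, let $h=\mathcal Kz$ and $z'=z-(\partial_++A)h$. Then $z'$ is odd, and so is $\mathcal Mz'=g-\mathcal L_1h$. But the even part of $\mathcal Mz'$ is $-\partial_xz'$. Hence $z'=0$. The argument is valid for distributions.

Next we remove $A$. Define a small family $m$ by $\hat m(\ell,j)=\mathrm i(\nu\cdot\ell-j)^{[\gamma_\ell]}\hat A(\ell,j)$. Since $A$ has zero average, $\partial_-m=-A$ at good $p$.

Let $G=Pe^m$. Then $G^{\pm1}-1$ are small families of operators on $L^2_0$ and on $H_0^{-1}$. At good $p$,
$$G^{-1}\mathcal MG=\partial_-+V\mathcal K+\mathcal R,$$
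where for all $p$ we define
$$\mathcal R=G^{-1}\big(P(V+q_2)\mathcal KG-PA(1-P)e^m\big)-V\mathcal K .$$
Both $\mathcal K$ and $1-P$ gain a derivative, and $PV\mathcal K=V\mathcal K$. So $\mathcal R$ is a small family of operators $H_0^{-1}\to L^2_0$.

**Step 3. Block diagonalization.** Let $O(\varphi)$ multiply $\mathbf 1_{\pm j}$ by $e^{\pm\mathrm i\varphi_j}$ for $j\in\mathbb S$, and fix the other basis vectors. By (4),
$$(UO)^{-1}(\partial_-+V\mathcal K+\mathcal R)\,UO=\partial_\nu-\mathrm i(\Lambda+R),\qquad R=\mathrm i(UO)^{-1}\mathcal R\,UO+R'.$$
Here $R'\mathbf 1_{\pm j}=\pm(\lambda_j-\nu_j)\mathbf 1_{\pm j}$ for $j\in\mathbb S$, and $R'$ vanishes on the other basis vectors.

By Lemma 6, $z_j=O(1/|j|)$ in $C^k(Q;H^{-1}_0)$. Since $\sum|j|^{1/2-2}<\infty$, $R$ is a small $\mathfrak A$-valued family. Lemma 7 now gives $Z$ and $\Psi$, and item 1 follows. Put
$$\mathcal W=GUO\Psi,\qquad D=\Lambda+Z,\qquad\mathcal N=\partial_\nu-\mathrm iD .$$
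At good $p$,
$$\mathcal M\mathcal W=\mathcal W\mathcal N.\tag{8}$$

Let $\Pi_0$ project $\ell^2$-valued functions of $\varphi$ onto the constants with values in $E_0$. Define $\mathcal N^\dagger$ to be $-\mathrm i(\nu\cdot\ell-D_j)^{[\gamma_\ell]}$ on each Fourier block $(\ell,j)\ne0$, and zero on the range of $\Pi_0$. It is tame by (T4). At good $p$ we have $\mathcal N\mathcal N^\dagger=1-\Pi_0$.

For $y_0\in E_0$ and a complex function $g$ odd in $x$, put
$$g_1=e^{-\psi}\rho^{-1}(g\circ\Phi^{-1}),\qquad\mathcal Ag=\mathcal W^{-1}g_1,\qquad\tilde h=\mathcal K\mathcal W(y_0+\mathcal N^\dagger\mathcal Ag).$$
The map $(y_0,g)\mapsto\tilde h$ is tame into $H^1_x$-valued families on $\mathbb T^d$. Suppose that $p$ is good and
$$\Pi_0\mathcal Ag+\mathrm iD_0y_0=0.\tag{9}$$
Then $\mathcal N(y_0+\mathcal N^\dagger\mathcal Ag)=\mathcal Ag$. By (8) and (7), $\mathcal L_1\tilde h=g_1$.

**Step 4. Regularity in $x$.** Fix a large constant $K\ge2\sup|\nu|$. Let $\mathcal E$ be the Fourier multiplier with symbol $K^2\langle\ell\rangle^2$ for $|j|\le K\langle\ell\rangle$, and $0$ otherwise. Because of this support condition, $\mathcal E$ maps $L^2_x$-valued families on $\mathbb T^d$ to scalar families on $\mathbb T^{d+1}$, with a fixed loss of derivatives.

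The symbol of $\partial_\nu^2-\partial_x^2+\mathcal E$ is at least $\frac14(j^2+K^2\langle\ell\rangle^2)$. For large $K$, the operator $\mathcal L_1+\mathcal E$ is therefore coercive, and so it is an isomorphism $H^1(\mathbb T^{d+1})\to H^{-1}(\mathbb T^{d+1})$. If $(\mathcal L_1+\mathcal E)h=g$, the same symbol bound gives
$$\|h\|_{H^{s+2}}\lesssim\|g\|_{H^s}+\|h\|_{H^{s+1}}+\|(A,q_1)\|_{C^s}\|h\|_{H^1}.$$
Absorb the middle term by interpolation with $H^1$. Then differentiate the equation up to $k$ times in $p$ and use Sobolev embedding. This shows that $(\mathcal L_1+\mathcal E)^{-1}$ is tame.

Define
$$h_1=(\mathcal L_1+\mathcal E)^{-1}(g_1+\mathcal E\tilde h),\qquad\mathcal H(y_0,g)=(e^\psi h_1)\circ\Phi .$$
The linear map $\mathcal H$ is defined for all $p$, is tame, and takes values in smooth functions odd in $x$. If $p$ is good and (9) holds, then $h_1=\tilde h$ by uniqueness in $H^1$. Hence in that case
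$$\mathcal L\,\mathcal H(y_0,g)=g.\tag{10}$$

**Step 5. The finite-dimensional part.** For $\zeta=(\zeta',\zeta'')\in\mathbb C^d\times\mathbb C^d$ put
$$\mathcal C\zeta=\partial_\eta F\cdot\zeta'+\sum_{j\in\mathbb S}\zeta''_j\sin\varphi_j\,e_j .$$
The family $\partial_{\eta_j}F+2\lambda_j\xi_j\cos\varphi_j\,e_j$ is small, and $|\xi_j|\ge\kappa$. So $\mathcal C$ is $O(\delta)$-close to an isomorphism $\mathbb C^{2d}\to\mathcal Y$ with bounded inverse.

Given $g\in\mathcal X$, consider the $4d$ linear equations for $(\zeta,y_0)$:
$$\Pi_0\mathcal A(g-\mathcal C\zeta)+\mathrm iD_0y_0=0,\qquad\Pi\,\mathcal H(y_0,g-\mathcal C\zeta)=0.\tag{11}$$
By tameness, the matrix of this system is bounded in $C^k$. We examine three of its four blocks.

* The block $y_0\mapsto\mathrm iD_0y_0$ is $O(\delta)$.
* We have $U^{-1}e_j=(\mathbf 1_j-\mathbf 1_{-j})/(2\mathrm i)$, so
$$\Pi_0\mathcal A(e^{\pm\mathrm i\varphi_j}e_j)=\pm\mathbf 1_{\pm j}/(2\mathrm i)+O(\delta).$$
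Thus the block $\Pi_0\mathcal A\mathcal C$ has a bounded inverse.
* Take $y_0=\mathbf 1_{\pm j}$ and $g=0$. Then $\tilde h=e^{\pm\mathrm i\varphi_j}e_j/\lambda_j+O(\delta)$ in $H^1(\mathbb T^{d+1})$, so $\mathcal L_1\tilde h=O(\delta)$ in $H^{-1}$. Hence $h_1-\tilde h=-(\mathcal L_1+\mathcal E)^{-1}\mathcal L_1\tilde h=O(\delta)$ in $H^1$. Thus the block $\Pi\mathcal H(\cdot,0):E_0\to\mathcal Y$ has a bounded inverse.

Up to $O(\delta)$, the matrix is block triangular with invertible diagonal blocks. So (11) has a unique solution for every $p$, and $\|(\zeta,y_0)\|_k\lesssim\|g\|_\sigma$.

Let $h=\mathcal H(y_0,g-\mathcal C\zeta)$. Then $\Pi h=0$, and by (10), $\mathcal Lh+\mathcal C\zeta=g$ at good $p$. Take the real part of this equation, and then its even part in $\varphi$. The terms containing $\zeta''$ disappear. Therefore
$$T(w)g=\big(\tfrac12\mathrm{Re}(h+Ih),\ \mathrm{Re}\,\zeta'\big)$$
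satisfies items 2 and 3.

**Step 6. Dependence on $w$.** All the constructions are pointwise in $p$: the values of $\nu$ and $Z$ at $p$ depend only on $\theta$, $a$ and $w(p)$.

Let $w\ne w'$ depend only on $\theta$ and satisfy the smallness condition with $\delta/4$. Let $p'\in[0,1]$ be the last coordinate of $\mathcal P$. Apply item 1 to the family
$$w+p'\,\frac{\delta\,(w'-w)}{2\|w'-w\|_\sigma}.$$
The resulting $\nu$ and $Z$ have bounded derivatives in $p'$. This family equals $w$ at $p'=0$ and $w'$ at $p'=2\|w'-w\|_\sigma/\delta\le1$. Item 4 follows, after replacing $\delta$ by $\delta/4$. ∎

## 5. The Newton scheme

Take $s_0=\sigma$, with $\sigma$ from Proposition 8. Start from $w_0=0$ and $r_0=F(0)$. For all $\theta\in Q$ define
$$h_n=-T(w_n)S_nr_n,\qquad w_{n+1}=w_n+S_nh_n,$$
$$r_{n+1}=(1-S_n)r_n+F(w_{n+1})-F(w_n)-F'(w_n)h_n .$$
At a parameter where $r_n=F(w_n)$ and $F'(w_n)T(w_n)=\mathrm{Id}$, this gives $r_{n+1}=F(w_{n+1})$. We first show that the scheme converges at every parameter.

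Put $W_n(s)=\|r_n\|_s+\|w_n\|_s\|r_n\|_{s_0}$, and suppose $\varepsilon+\|w_n\|_{s_0}\le\delta$. By (T1),
$$\|w_n\|_s\,W_n(s_0+b)\lesssim W_n(s+b).\tag{12}$$
The frequencies of $w_n$ are at most $2N_n$, so $\|w_n\|_{s+b}\lesssim N_n^b\|w_n\|_s$. Proposition 8 then gives
$$\|h_n\|_{s+2}\lesssim N_n^{\sigma+2}W_n(s).\tag{13}$$
By (T2) and Taylor's formula, for $\|w\|_{s_0}$ and $\|g\|_{s_0}$ small,
$$\|F'(w)g\|_s\lesssim\|g\|_{s+2}+\|w\|_{s+2}\|g\|_{s_0},$$
$$\|F(w+g)-F(w)-F'(w)g\|_s\lesssim\|g\|_{s_0}\big(\|g\|_{s+2}+\|w\|_{s+2}\|g\|_{s_0}\big).$$

Now $r_{n+1}$ is the sum of $(1-S_n)r_n$, of $F'(w_n)(S_n-1)h_n$, and of the Taylor remainder with $g=S_nh_n$. Put $\sigma'=2\sigma+6$. From (T1), (12) and (13),
$$\|r_{n+1}\|_s\lesssim N_n^{\sigma'}\big(N_n^{-b}W_n(s+b)+W_n(s_0)W_n(s)\big).\tag{14}$$
Also,
$$\|w_{n+1}\|_s\|r_{n+1}\|_{s_0}\lesssim\|w_n\|_s\|r_{n+1}\|_{s_0}+N_n^{\sigma'}W_n(s)\|r_{n+1}\|_{s_0}.$$
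Bound the first term using (14) at $s_0$ and (12). Bound the second using (14) at $s_0$ with $b=0$. This proves (3) with exponent $2\sigma'$.

Since $W_0(s)\lesssim\varepsilon$, Lemma 4 applies for small $\varepsilon$. Hence $r_n\to0$ and $w_n\to w_\infty$ in every norm, with $\|w_\infty-w_n\|_s\lesssim\varepsilon N_n^{-1}$. For $0\le n\le\infty$ write $(\nu^n,Z^n)=(\nu(w_n),Z(w_n))$. Proposition 8 gives
$$\|\nu^n-\bar\omega\|_k+\|Z^n\|_k\lesssim\varepsilon,\qquad|\nu^n-\nu^\infty|+|Z^n-Z^\infty|\lesssim N_n^{-1}.\tag{15}$$

Call $(\theta,a)$ *successful* if all the pairs $(\nu^n,Z^n)$, $0\le n\le\infty$, are nonresonant at $\theta$. In that case $r_n=F(w_n)$ for all $n$, so $F(w_\infty)=0$. The frequency $\omega=c\,\nu^\infty$ is Diophantine by (D1). Moreover $\omega-\bar\omega=O(\varepsilon)$, and $\tilde u=\varepsilon(1-\Pi)v_\infty$ is $O(\varepsilon^2)$ in every $C^s$ norm. So $a$ is realized when $\varepsilon$ is small.

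## 6. Measure estimates

We use the classical sublevel estimate (see [Ru]). If $\|g\|_{C^k(Q)}\le C$, and at each point of $Q$ some derivative of $g$ of order $0,\dots,k-1$ has modulus at least $c>0$, then
$$\big|\{\theta\in Q:\ |g|<\alpha\}\big|\le C'\alpha^{\mu_0},\qquad\mu_0=1/(k-1),\tag{16}$$
where $C'$ depends only on $c,C,k,Q$.

**Lemma 9.** *There are $\ell_0,\delta_0,\mu,C>0$, independent of $\gamma$ and $\tau$, with the following property. Let $\|\nu-\bar\omega\|_k+\|Z\|_k\le\delta_0$, $|\ell|\ge\ell_0$ and $0<\alpha\le1$. Then the set $B_\ell(\alpha)$ of $\theta\in Q$ where some divisor at $\ell$ has $\Delta<\alpha$ has measure at most $C|\ell|\alpha^\mu$.*

*Proof.* By Lemma 6, each divisor has the form $L=(\nu\cdot\ell+n)\mathrm{Id}+O(1)$ in $C^k$, with $n\in\mathbb Z$. Here $n=-j$ for (D2) and $n=j'-j$ for (D3). Only divisors with $|n|\le C|\ell|$ can have $\Delta<1$.

For such a divisor, $g=(\nu\cdot\ell+n)/|\ell|$ is bounded in $C^k$. By (A1), its $r$-jet is bounded away from zero, uniformly on $Q$. Let $q\le4d^2$ be the size of $L$. If a function has a nonzero $r$-jet, then its $q$-th power has a nonzero $qr$-jet. By compactness in the space of $(k-1)$-jets, the $(k-1)$-jet of $g^q$ is bounded away from zero. Now
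$$\det(L/|\ell|)=g^q+O(1/|\ell|)\quad\text{in }C^k .$$
For $|\ell|\ge\ell_0$, apply (16) to the real part of this function. We obtain $|\{\Delta(L)<\alpha\}|\le C\alpha^{\mu_0}$.

Let $M\ge1$. A divisor (D3) with $|j|,|j'|\ge M$ is a scalar. By Lemma 6 and the weight in $\mathfrak A$, it equals $\nu\cdot\ell+n+O(M^{-1/4})$. So the sublevel sets of all these divisors lie in the $O(|\ell|)$ sets $\{|\nu\cdot\ell+n|<\alpha+CM^{-1/4}\}$. The other relevant divisors number $O(M|\ell|)$. Therefore
$$|B_\ell(\alpha)|\le C|\ell|\big(M\alpha^{\mu_0}+(\alpha+M^{-1/4})^{\mu_0}\big).$$
Take $M=\alpha^{-\mu_0/2}$ and $\mu=\mu_0^2/8$. ∎

Fix $\tau=(d+3)/\mu$. Let $Q_\gamma$ be the set of $\theta\in Q$ where, for all $\ell$, every divisor of $(\bar\omega,0)$ at $\ell$ has $\Delta\ge8\gamma_\ell$.

**Almost every admissible $\theta\in Q$ lies in some $Q_\gamma$.** By Lemma 9 and Borel–Cantelli, for almost every $\theta$ the unperturbed divisors satisfy $\Delta\ge\langle\ell\rangle^{-\tau}$ for all but finitely many $\ell$. Considering multiples of $\ell$, we deduce that $\bar\omega\cdot\ell\notin\mathbb Z$ for $\ell\ne0$.

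Fix one of the finitely many remaining $\ell$. The divisors at $\ell$ are scalar multiples of the identity. They are nonzero by (A2) and the simplicity of the spectrum. By Lemma 6 they can accumulate only at numbers $\bar\omega\cdot\ell+n$ with $(\ell,n)\ne0$, and these are nonzero. So they are bounded away from zero, which proves the claim.

**Most pairs $(\theta,a)$ are successful.** Fix $\gamma$, $\kappa$ and a small $a$ in the cone. By (15), the divisors of $(\nu^n,Z^n)$ differ from the unperturbed ones by $O(\varepsilon\langle\ell\rangle)$. On $Q_\gamma$, nonresonance can therefore fail only for $|\ell|\ge c\,\varepsilon^{-1/(\tau+1)}$.

Again by (15), there is $n_\ell=O(\log|\ell|)$ such that, for $n\ge n_\ell$, the values of $\Delta$ at steps $n$ and $\infty$ differ by at most $\gamma_\ell$. Write $B^n_\ell$ for the sets of Lemma 9 associated with $(\nu^n,Z^n)$. The unsuccessful $\theta\in Q_\gamma$ lie in
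$$\bigcup_{|\ell|\ge c\varepsilon^{-1/(\tau+1)}}\Big(B^\infty_\ell(5\gamma_\ell)\cup\bigcup_{n<n_\ell}B^n_\ell(4\gamma_\ell)\Big).$$
The term with index $\ell$ has measure $\lesssim|\ell|^{-d-2}\log|\ell|$. So the union has measure $\lesssim\varepsilon^{1/(\tau+1)}$.

Success is a Borel condition on $(\theta,a)$, since all our objects are pointwise limits of continuous ones. For large $i$, let $b_i(\theta)$ be $2^{id}$ times the measure of the unsuccessful $a$ in the cone with $|a|\le2^{-i}$. By Fubini,
$$\int_{Q_\gamma}b_i\,d\theta\lesssim2^{-i/(\tau+1)}.$$
These integrals are summable, so $b_i(\theta)\to0$ for almost every $\theta\in Q_\gamma$.

Finally let $\kappa$ and $\gamma$ tend to zero along sequences. The complement of the cone has density $O(\kappa)$. This proves the existence part of Theorem 1.

## 7. Linear stability

Take a successful pair and use the objects of Section 4 at $w_\infty$. Define $\Sigma\mathbf 1_j=\mathbf 1_{-j}$. We have $\bar z_j=Jz_j=z_{-j}$. So under $UO$, complex conjugation and the reflection $IJ$ become
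$$(\mathsf Cy)(\varphi)=\Sigma\overline{y(\varphi)},\qquad(\mathsf Ty)(\varphi)=\Sigma y(-\varphi).$$

The operator $\mathcal M$ is real and anticommutes with $IJ$, while $G$ is real and commutes with $IJ$. Hence $\mathcal N_0$ and $\mathrm iR_0$ in Lemma 7 commute with $\mathsf C$ and anticommute with $\mathsf T$. Equation (6) has a unique solution with $[X_n]=0$. By induction, every $X_n$ therefore commutes with $\mathsf C$ and $\mathsf T$, and the symmetries of $\mathcal N_n$ and $\mathrm iR_n$ persist. In the limit,
$$\Sigma\bar D\Sigma=\Sigma D\Sigma=-D .$$
In particular $D$ is real.

The $d$ functions $\partial_{\varphi_j}u$ are linearly independent solutions of $\mathcal Lh=0$. They are odd in $x$ and invariant under $IJ$. The injective map
$$h\mapsto y=\mathcal W^{-1}(\partial_++A)\big(e^{-\psi}\,h\circ\Phi^{-1}\big)\tag{17}$$
sends them to solutions of $\mathcal Ny=0$ with $\mathsf Ty=-y$. By (D2), these solutions are constants in $E_0$. So $D_0$ vanishes on the whole $(-1)$-eigenspace of $\Sigma$ in $E_0$, which has dimension $d$. Since $D_0$ anticommutes with $\Sigma$, we get $D_0^2=0$. The other blocks of $D$ are real numbers. Therefore $\|e^{\mathrm it'D}\|\lesssim1+|t'|$.

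We have $\Phi(\omega t,x)=(\nu t',x')$, where $t'=ct-\beta^e(\omega t,x)$ and $x'=x+\beta^o(\omega t,x)$. The conjugation identities of Steps 1–3 restrict to the lines $\varphi=\omega t$ and $\varphi=\nu t'$. Thus (17) turns the linearized equation into $dy/dt'=\mathrm iDy$, and $\|y\|_{\ell^2}$ is equivalent to the energy norm on the curve $t'=\text{const}$.

These curves are uniformly spacelike and lie within bounded distance of the lines $t=t'/c$. The standard energy inequality transfers the bound $O(1+|t|)$ to those lines. This completes the proof of Theorem 1. ∎

## 8. Applications

### Proof of Corollary 2

Here $\lambda_j=\sqrt{j^2+m}$ for $j\ge1$, and $\partial_m^i\lambda_j=c_i(j^2+m)^{1/2-i}$ with $c_i\ne0$. For any $n$ distinct values of $j$, the matrix of derivatives of orders $1,\dots,n$ is a Vandermonde matrix up to nonzero factors. So (A1) holds for every $m>0$.

It also follows that the analytic functions $\lambda_j$, $j\ge1$, are linearly independent. Hence (A2) fails for at most countably many $m$. Apply Theorem 1 to each of the countably many sets $\mathbb S$. ∎

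### Proof of Theorem 3

With $\mathsf u=\mathsf w_t$ and $\mathsf v=\bar{\mathsf v}+\mathsf w_y$, system (2) becomes
$$\mathsf w_{tt}+\partial_y\big[(1+\mathsf w_y/\bar{\mathsf v})^{-\Gamma}\big]=0 .$$
Its linear part is $\mathsf w_{tt}=(\mathsf c^2\mathsf w_y)_y$. Make the Liouville transformation
$$\mathsf L=\frac1\pi\int_0^\pi\frac{dy}{\mathsf c},\qquad x=\frac1{\mathsf L}\int_0^y\frac{dy'}{\mathsf c},\qquad\mathsf w(t,y)=\mathsf c^{-1/2}\,u(t/\mathsf L,x).$$
The result is (1), with $V=(\mathsf c^{1/2})_{xx}/\mathsf c^{1/2}$ and $\lambda_j=\mathsf L\Omega_j$. Hypotheses (H1) and (H2) hold when $\theta=\mathsf s$ ranges over any finite-dimensional affine space of smooth even functions. The eigenvalues are simple, so $\lambda_j$ is real analytic in $\mathsf s$ for the uniform norm.

At $\mathsf s=0$ the modes are $\sin jy$. A variation $\dot{\mathsf s}$ changes $\log\mathsf c$ at the rate $g=-\dot{\mathsf s}/(2\Gamma)$. First order perturbation theory gives
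$$\frac{\dot\Omega_j}{\Omega_j}=\frac1\pi\int_0^\pi g\,(1+\cos2jy)\,dy,\qquad\frac{\dot{\mathsf L}}{\mathsf L}=-\frac1\pi\int_0^\pi g\,dy .$$
Therefore, for $j,n\ge1$,
$$d\lambda_j(0)[\cos2ny]=-\frac{j}{4\Gamma}\,\delta_{jn}.\tag{18}$$

Consider the following countable collection of analytic functions of $\mathsf s$:

* the Jacobian $\det\big(d\lambda_j(\mathsf s)[\cos2ny]\big)_{j,n\in\mathbb S}$;
* the functions $\bar\omega\cdot\ell+\lambda_j-\lambda_{j'}$ in (A2).

By (18), none of them vanishes identically on $E_{\mathbb S}=\mathrm{span}\{\cos2jy:j\in\mathbb S\}$. A profile $\mathsf s$ at which none of them vanishes is admissible in any finite-dimensional affine space containing $\mathsf s+E_{\mathbb S}$.

(a) By analyticity, almost every $\mathsf s\in E$ is admissible. Apply Theorem 1.

(b) Let $\Xi$ be one of the functions above, and put $E^N=\mathrm{span}\{\cos ny:n\le N\}$. By continuity of $\Xi$ and density of trigonometric polynomials, the events $\{\Xi\equiv0\text{ on }\mathsf s+E^N\}$ decrease to the empty set. Outside the $N$-th event, conditionally on $(g_n)_{n>N}$, analyticity gives $\Xi(\mathsf s)\ne0$ almost surely. Hence almost surely $\mathsf s$ is admissible in the affine space $\mathsf s+E_{\mathbb S}$.

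The set of pairs $(\mathsf s,a)$ with $a$ realized is the projection of a Borel subset of a Polish space, so it is universally measurable. We may therefore condition on all the $g_n$ except $g_{2j}$, $j\in\mathbb S$, apply Theorem 1 on $\mathsf s+E_{\mathbb S}$, and use Fubini. Thus almost surely $\mathsf s$ carries $\mathbb S$. There are only countably many $\mathbb S$. ∎
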